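\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{teore}{Theorem}[section]
\newtheorem{lem}[teore]{Lemma}
\newtheorem{prop}[teore]{Proposition}
\newtheorem{coro}[teore]{Corollary}
\newtheorem{defi}[teore]{Definition}
\newtheorem{obs}[teore]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathfrak e}
\newcommand{\jj}{\mathfrak j}
\newcommand{\nn}{\mathfrak n}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\la}{\lessapprox}
\newcommand{\ls}{\lesssim}
\newcommand{\tO}{\widetilde O}
\newcommand{\ep}{\varepsilon}
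\newcommand{\one}{\mathbf 1}
\newcommand{\ps}{\psi^{\mathrm s}}
\newcommand{\pl}{\psi^{\mathrm l}}
\newcommand{\us}{u^{\mathrm s}}
\numberwithin{equation}{section}

\title[Type II blow-up for the energy-critical Schr\"odinger equation]{Type II blow-up solutions for the energy-critical Schr\"odinger equation in dimensions six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B44, 35B33.}
\keywords{Nonlinear Schr\"odinger equation; Energy-critical; Ground state solutions; Type II blow-up; Two-bubble solutions.}

\begin{document}

\begin{abstract}
We prove that in every dimension $n\geq6$ the focusing energy-critical Schr\"odinger equation has solutions that blow up in finite time while remaining bounded in $H^1$. The solutions are not radial. They consist of two ground states, which revolve around each other and collapse to a point, and of an arbitrarily small radiation field, which extracts their mass by resonating with the rotation.
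\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the initial-value problem
\begin{equation}\label{nls}
\begin{cases} i\partial_tu+\Delta u+f(u)=0,\\ u(x,0)=u_0(x),\end{cases}
\qquad f(u)=|u|^{p-1}u,\quad p=\frac{n+2}{n-2},
\end{equation}
where $u:\R^n\times\R\to\C$ and $n\geq6$. For $n=6$ the nonlinearity is quadratic, and \eqref{nls} is a one-component member of the class of systems considered by Noguera and Pastor \cite{NP}. The flow conserves the mass and the energy,
\[
M(u)=\frac12\int|u|^2\,dx,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-F(u)\Big)dx,\qquad F(u)=\frac{|u|^{p+1}}{p+1}.
\]
The energy is invariant under the scaling $u\mapsto u_\lambda=\lambda^{-(n-2)/2}u(\cdot/\lambda)$. The ground state
\[
W(x)=\Big(1+\frac{|x|^2}{n(n-2)}\Big)^{-(n-2)/2}
\]
solves $\Delta W+W^p=0$. Its rescaled copies are called bubbles.

Since the problem is energy-critical, the existence time given by the local theory depends on the profile of $u_0$ and not only on its norm. As is remarked in \cite[Section 2.4]{NP}, an a priori bound in $H^1$ therefore does not produce a global solution by iteration. One would like to know whether bounded solutions can really break down.

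\begin{defi}
A solution of \eqref{nls} with maximal forward interval $[0,T^*)$ is a type II blow-up solution if $T^*<\infty$ and $\sup_{t<T^*}\|\nabla u(t)\|_{L^2}<\infty$.
\end{defi}

Let us recall what is known. If $E(u_0)<E(W)$ and $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$, the solution is global and scatters. This was shown by Kenig and Merle \cite{KM} for radial data and $n=3,4,5$, and by Killip and Visan \cite{KV} for general data and $n\geq5$. When the second inequality is reversed, virial arguments give blow-up for radial data in $H^1$. For quadratic systems the corresponding results are in \cite{IKN}, \cite{NP} and \cite{GMXZ}, and the threshold $E(u_0)=E(W)$ is treated in \cite{DM} and \cite{LZ}. Virial arguments do not describe the singularity.

Type II blow-up solutions have been constructed in dimension three, by Schmid \cite{Sch} and, from smooth data, by Kim \cite{Kim}. These works followed the infinite-time construction of Ortoleva and Perelman \cite{OP}. In high dimensions, Jendrej \cite{Jen} ($n\geq7$) and Jendrej, Li and Xu \cite{JLX} ($n=6$) obtained radial solutions with two concentric bubbles, but there the concentration takes infinite time. To our knowledge, no type II blow-up solution of \eqref{nls} was known in any dimension $n\geq6$. For the energy-critical heat equation with $n\geq7$, type II blow-up has been excluded near the ground state \cite{CMR} and for non-negative solutions \cite{WW}; see also \cite{KiMe}.

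Our goal is to show that \emph{\eqref{nls} has type II blow-up solutions in every dimension $n\geq6$}. For each sufficiently small $\eta>0$ we construct a solution such that
\[
u(t)=e^{i\theta(t)}\Big(W_{\lambda(t)}(\cdot-z(t))+W_{\lambda(t)}(\cdot+z(t))\Big)+u^*+o_{H^1}(1)\qquad\text{as }t\to T^*.
\]
Here $u^*$ is as small as we wish in $H^1$, $\lambda(t)=(T^*-t)^{\nu}$ with an explicit $\nu=\nu(n,\eta)>\frac12$, and $|z(t)|\sim(T^*-t)^{\nu-\eta}$. The point $z(t)$ winds around the origin infinitely many times. The precise statement is Theorem \ref{main}.

The mechanism is the following. Since $W\in L^2$, a bubble can shrink only by giving away its mass. A bubble at rest has time frequency zero and couples very weakly to radiation. However, two bubbles of size $\lambda$ at distance of order $\lambda/\delta$ attract each other, and they can move on a circular orbit with angular velocity $\Omega\approx\delta^{n/2}\lambda^{-2}$. Such a pair resonates with free waves of angular momentum $2$ and $4$. If it emits two units of mass into the first channel and absorbs one from the second, it loses mass and keeps its angular momentum. In every dimension, the waves needed to halve the mass have energy about $\delta$. We let $\delta$ tend to zero slowly, so that the total energy of these waves is finite.

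The main difficulty is that the binding energy of the pair is only $\delta^{n-2}$, far below the energy of the waves. We avoid high-order expansions by choosing the radiation through a fixed point argument, so that the exchange of mass, angular momentum and energy can be read from exact identities. In particular, the spontaneous emission of the pair is balanced by incoming waves, an idea borrowed from the half-advanced, half-retarded fields of Wheeler and Feynman \cite{WF}.

We also use several known techniques: compactness of solutions started near the singular time \cite{Mer}, topological selection of unstable modes \cite{CMM}, localized virial corrections to energy estimates \cite{RS,Jen}, reduced equations for strongly interacting bubbles \cite{MR}, and the decomposition into incoming and outgoing waves \cite{Enss,Tao}.

The paper has the following structure. Section \ref{s2} contains notation, known results and the reference orbit. In Section \ref{s3} we introduce a class of radiation fields. Section \ref{s4} describes the dynamics near a pair of ground states. In Section \ref{s5} we choose the radiation and compute its exchange with the pair. The blow-up theorem is stated and proved in Section \ref{s6}.

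\section{Preliminaries}\label{s2}

\subsection{Notation}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^n)$, $2^*=\frac{2n}{n-2}$, $2_*=\frac{2n}{n+2}$, $(a,b)=\int a\bar b$ and $\langle a,b\rangle=\mathrm{Re}\,(a,b)$. We fix a smooth radial function $0\leq\chi\leq1$ that equals $1$ for $|x|\leq1$ and $0$ for $|x|\geq2$, and we set $P_{\leq k}=\chi(-i\nabla/k)$. The \emph{spectrum} of a function is the support of its spatial Fourier transform. Since $p\leq2$,
\begin{equation}\label{taylor}
|f(a+b)-f(a)-f'(a)b|\ls\min\big(|b|^p,\,|a|^{p-2}|b|^2\big).
\end{equation}

We identify $\R^2\times\{0\}$ with $\C$ and put $\zeta=x_1+ix_2$. All solutions and sources below are \emph{symmetric}, which means even in $x$ and radial in $(x_3,\dots,x_n)$. Let
\[
\A=-i(x_1\partial_2-x_2\partial_1),\qquad L(u)=\tfrac12\langle\A u,u\rangle.
\]
The projection $\Pi_m$ onto the \emph{mode} $\A=m$ is an average of rotations, so it is a contraction on every $L^q$. Symmetric functions have only even modes.

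Suppose that $\phi$ has spectrum in $|\xi|\leq k$. If $\phi$ has mode $m$, it vanishes to order $|m|$ on $\{\zeta=0\}$, and Bernstein's inequality gives
\begin{equation}\label{bern}
|\phi(x)|\ls k^{(n-2)/2}\frac{(k|x|)^{|m|}}{|m|!}\|\phi\|_{2^*}.
\end{equation}
If $\|\phi\|_{2^*}\ls1$, the Bernstein and H\"older inequalities give
\begin{equation}\label{sep}
\|\phi\|_{\frac{2n}{n-4}}+\|\phi\|_{n(p-1)}^{p-1}\ls k,\qquad
\int\big(|\phi|^p|a|+|\phi||a|^p\big)\ls k\|a\|_2+(k\|a\|_2)^p.
\end{equation}

\subsection{Local theory and the linearized operator}
We use freely the dispersive estimates and the endpoint Strichartz estimates \cite{KT}. In particular,
\begin{equation}\label{disp}
\|e^{it\Delta}P_{\leq k}a\|_{2^*}\ls(|t|+k^{-2})^{-1}\|a\|_{2_*}.
\end{equation}

The following facts are standard; see \cite[Chapter 4]{Caz} and \cite{TV}. For $u_0\in H^1$ there is a unique maximal solution in $C_tH^1\cap L^2_{t,\mathrm{loc}}W^{1,2^*}$, and it depends continuously on $u_0$. If $\|\nabla u_0\|_2\ls1$ and $\|\nabla e^{it\Delta}u_0\|_{L^2(J;L^{2^*})}$ is small, the solution exists on $J$ and $\|\nabla u\|_{L^2(J;L^{2^*})}\ls1$.

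If moreover $\A u_0\in L^2$, then $\A u\in C_tL^2\cap L^2_{t,\mathrm{loc}}L^{2^*}$ and $L(u)$ is conserved. This follows from the Strichartz estimates for the difference between $u$ and its rotations.

For a smooth compactly supported vector field $X(t,x)$, let $A_X=X\cdot\nabla+\frac12\operatorname{div}X$ and $P_X(u)=\frac12\mathrm{Im}\int\bar u\,X\cdot\nabla u$. Then
\begin{equation}\label{virial}
\frac{d}{dt}P_X(u)=S_X(u)+P_{\partial_tX}(u),
\end{equation}
where, with $E'(u)=-\Delta u-f(u)$,
\[
S_X(u)=\langle A_Xu,E'(u)\rangle=\int\Big(\mathrm{Re}\,DX(\nabla u,\nabla\bar u)-\tfrac14|u|^2\Delta\operatorname{div}X-\tfrac1n|u|^{p+1}\operatorname{div}X\Big).
\]

Let $\LL=-\Delta-f'(W)$ and $\Lambda=\frac{n-2}2+x\cdot\nabla$. On $\dot H^1$ the form $\langle\LL h,h\rangle$ has exactly one negative direction, and its kernel is spanned by $iW,\Lambda W,\partial_1W,\dots,\partial_nW$. There are $\nu_0>0$ and radial Schwartz functions $Y_\pm$ with
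\[
-i\LL Y_\pm=\pm\nu_0Y_\pm,\qquad\langle Y_+,iY_-\rangle\neq0.
\]
For these facts see \cite{DM,LZ,Jen}. The form has signature $(1,1)$ on the span of $Y_\pm$. Hence it is non-negative on $\{\langle h,iY_\pm\rangle=0\}$, and vanishes there only on the kernel. As it is a compact perturbation of $\|\nabla h\|_2^2$, we obtain
\begin{equation}\label{coer1}
c\|\nabla h\|_2^2\leq\langle\LL h,h\rangle+C\sum_\pm\langle h,iY_\pm\rangle^2+C\sum_{Z\in\{iW,\Lambda W,\partial_lW\}}\langle h,\chi Z\rangle^2.
\end{equation}

\subsection{The reference orbit}
We work on a time interval $(0,t_0]$, with the singularity at $t=0$, and reverse time at the end. We choose, in this order, a large integer $\gamma=\gamma(n)$, a small $\ep>0$, a small $\eta\leq\ep/\gamma^2$, and a small dyadic number $t_0$.

Put $m_0=\|W\|_2^2$, $q_0=\int W^p$ and $\kappa=2^{2-n}q_0m_0^{-1}\lim_{|x|\to\infty}|x|^{n-2}W$. With $d_n=\frac14(n^2+4n-28)$, define
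\begin{equation}\label{ref}
\begin{gathered}
\delta=t^\eta,\qquad\lambda_0^2=t\delta^{d_n},\qquad r_0=\lambda_0/\delta,\qquad\e=\delta^{n-2},\qquad\ell_0^2=\tfrac{n-2}2\kappa\delta^{n-4},\\
\Omega=2\ell_0/r_0^2,\qquad M_0=m_0\lambda_0^2,\qquad L_0=M_0\ell_0,\qquad E_0=\tfrac{n-4}2m_0\kappa\e.
\end{gathered}
\end{equation}
The second line gives the angular velocity, mass, angular momentum and excess energy of two bubbles of size $\lambda_0$ on a circular orbit of radius $r_0$. Note that $E_0'=\Omega M_0\ell_0'$.

We call $I_j=[2^j,2^{j+1}]\subset(0,t_0]$ the \emph{stage} $j$. Estimates on $I_j$ are written in the \emph{units of stage} $j$, that is, after the rescaling of \eqref{nls} that makes $\lambda_0(2^j)=1$. In these units $I_j$ has length $T=\delta^{-d_n}$, and we set
\[
\ell=\delta^{(n-4)/2},\qquad N=\delta^{n/4},\qquad K=\delta^{-\ep}N,\qquad A=\delta^{-1}\ell N^{(n-2)/2}.
\]
In these constants $\delta$ is frozen at $\delta_j=\delta(2^j)$. We add the index of the stage when necessary. One has
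\begin{equation}\label{num1}
r_0\approx\delta^{-1},\quad\Omega\approx N^2=\delta^2\ell,\quad\e=\delta^2\ell^2,\quad T=\frac{\delta}{N^{n-2}\ell^3},\quad A^2T=\frac1{\delta\ell}.
\end{equation}
Since $n\geq6$, we have $\ell\leq\delta$ and $N^{n-4}\leq\delta^3$, and also
\begin{equation}\label{num2}
A\leq\delta\e^{1/2},\qquad T^{-1}\leq\delta^4\e,\qquad A^2N^{-2}\leq\delta^2\ell,\qquad A^2T(N^2T)^{-2/3}\leq\ell.
\end{equation}

A constant $C$ in an exponent depends only on $n$. We write $a\la b$, or $a=\tO(b)$, if $|a|\ls\delta^{-C\ep}b$. This notation absorbs powers of $|\log\delta|$ and, because $t_0$ is small, constants depending on $\eta$. A quantity is \emph{negligible} if it is $O(\delta^{c\gamma-C})$ with $c=c(n)>0$.

When we compare stages $i$ and $j$ we put $\omega=2^{i-j}$. Lengths in stage $i$ are $\omega^{1/2+O(\eta)}$ times the corresponding lengths in stage $j$. If $\delta_j^{\gamma^2}\leq\omega\leq\delta_j^{-\gamma^2}$, the factors $\omega^{O(\eta)}$ are absorbed by $\la$.

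\section{The radiation field}\label{s3}

A \emph{source} of stage $j$ is a symmetric function $G(t,x)$, vanishing for $t\notin I_j$, with modes in $\{-2,2,4\}$ and spectrum in $|\xi|\leq2K$. We use two sets of sources:
\begin{align*}
\X_j&=\big\{G:\ \sup_t\|\langle Nx\rangle G(t)\|_1\leq\delta^{-1-\ep}\ell\big\},\\
\Y_j&=\big\{G:\ \|G\|_{L^2L^{2_*}}^2\leq\delta^2\ell,\ \ \sup_t\|\langle Nx\rangle G(t)\|_1\leq\delta^{-n\gamma}\big\}.
\end{align*}
They are closed, bounded and convex in $L^2(I_j;L^{2_*})$. By Bernstein's inequality, $\|G(t)\|_{2_*}\la A$ for $G\in\X_j$. Set
\[
\D G=i\int e^{-is\Delta}G(s)\,ds,\qquad\|\phi\|_*=N^{-(n-2)/2}\sum_{l=0}^2N^{-l}\|\nabla^l\phi\|_\infty.
\]

\begin{lem}\label{decay}
Let $J\subset I_i$ be an interval and $\phi(t)=e^{it\Delta}\D(\one_JG)$.
\begin{itemize}
\item[(i)] In the units of stage $i$, for all $t\in\R$,
\begin{align*}
&\|\phi(t)\|_2\la(\delta\ell)^{-1/2},\quad\|\phi(t)\|_{2^*}\la A&&\text{if }G\in\X_i,\\
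&\|\phi\|_{L^\infty L^2\cap L^2L^{2^*}}\ls\delta\ell^{1/2}&&\text{if }G\in\Y_i.
\end{align*}
If $G\in\Y_i$ and $\operatorname{dist}(t,J)\gtrsim T$, then $\|\phi(t)\|_{2^*}\ls\delta(\ell/T)^{1/2}$.
\item[(ii)] Let $G\in\X_i$, $t\in I_j\setminus J$ and $\delta_j^{\gamma^2}\leq\omega\leq\delta_j^{-\gamma^2}$. In the units of stage $j$, with $\tau=\min(T,\operatorname{dist}(t,J))$,
\[
\|\phi(t)\|_{2^*}\la A\min(1,\omega)\langle N^2\tau\rangle^{-1/3},\qquad\|\phi(t)\|_*\la A\min(1,\omega)\langle N^2\tau\rangle^{-2}.
\]
For smaller $\omega$ these bounds hold with $\omega^{1/2}$ in place of $\omega$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from the Strichartz estimate and \eqref{disp}.

For (ii), we first use the units of stage $i$. Split $J$ according to the dyadic distance $s\geq N^{-2}$ from $t$. Each piece contributes $\tO(As^{1/2})$ in $L^2$. By the $L^1$--$L^\infty$ estimate it contributes $\tO(A(N^2s)^{1-n/2})$ in $\|\cdot\|_*$. By interpolation it contributes $\tO(A(N^2s)^{-(n-2)/(2n)})$ in $L^{2^*}$. Times at distance less than $N^{-2}$ contribute $\tO(A)$. Since $\frac n2-1\geq2$ and $\frac{n-2}{2n}\geq\frac13$, this proves (ii) for $i\geq j-1$.

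If $i<j-1$, then $J$ has length at most $T$ and lies at distance $\approx T/\omega$ from $t$. The two bounds gain the factors $\omega^{n/2}$ in $\|\cdot\|_*$ and $\omega$ in $L^{2^*}$. Changing units leaves the $L^{2^*}$ norm unchanged and multiplies $\|\cdot\|_*$ by at most $\omega^{-(n+2)/4-C\eta}$. We conclude because $\frac n2-\frac{n+2}4\geq1$.
\end{proof}

Fix a starting time $t_{\rm in}=2^{k}<t_0$. Only stages $j\geq k$ are used, and no estimate will depend on $k$. Let $C_0$ be a large constant depending on $n$. A \emph{radiation field} is a function
\begin{equation}\label{psi}
\psi=\sum_j\psi_j,\qquad\psi_j(t)=e^{it\Delta}\D\Big(H_j-\one_{(t,\infty)}\big(G_j^1+\tfrac12G_j^2\big)\Big),
\end{equation}
with $H_j\in C_0\X_j$, $G_j^1\in\X_j$ and $G_j^2\in\Y_j$. If $u$ solves \eqref{nls}, then $w=u-\psi$ solves
\begin{equation}\label{weq}
i\partial_tw+\Delta w+f(u)=G^*,\qquad G^*=\sum_j\big(G_j^1+\tfrac12G_j^2\big).
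\end{equation}

On stage $j$ we split $\psi=\ps+\pl$, where the large-scale part $\pl$ is the sum of the $\psi_i$ with $\omega>\delta_j^{-\gamma^2}$. Its spectrum lies in $|\xi|\leq\delta^{\gamma^2/3}$.

\begin{lem}\label{rad}
Each $\psi_i$ satisfies, in its own units and for all $t$,
\begin{equation}\label{rad0}
\|\nabla\psi_i(t)\|_2\la\delta_i^{1/2},\qquad\|\psi_i(t)\|_2\ls\delta_i^{-C},\qquad\|\psi_i(t)\|_{2^*}\la\delta_i\e_i^{1/2}.
\end{equation}
In particular, $\sup_t\|\psi(t)\|_{H^1}\to0$ as $t_0\to0$, in the original units. In the units of stage $j$ we have $\sup_{t\in\R}\|\ps(t)\|_{2^*}\la\delta\e^{1/2}$, and for $t\in I_j$,
\begin{gather}
\|\ps(t)\|_{2^*}\la A+b(t)\qquad\text{with }\ \|b\|_{L^2(I_j)}^2\la\delta^2\ell,\label{rad1}\\
\|\psi(t)\|_\infty+\delta^{-1}\|\nabla\psi(t)\|_\infty\la\delta\e.\label{rad2}
\end{gather}
\end{lem}

\begin{proof}
Lemma \ref{decay}(i), \eqref{num1} and \eqref{num2} give \eqref{rad0}. The numbers $\delta_i$ form a geometric sequence, and $\ps$ contains $O(|\log\delta|)$ stages later than $j$. The next two assertions follow by summation. So does \eqref{rad1}, because $G_i^2$ does not appear in $\psi(t)$ when $i<j$.

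For $i\geq j$, Bernstein's inequality gives $\|\psi_i\|_\infty\ls K_i^{(n-2)/2}\|\psi_i\|_{2^*}$, with one more factor $K_i$ for the gradient. Here $K_i\leq K\leq\delta$ decreases geometrically in $i$. For $i<j$ we use Lemma \ref{decay}(ii) and $AN^{(n-2)/2}\leq\delta\e$. This proves \eqref{rad2}.
\end{proof}

\section{Dynamics near a pair of ground states}\label{s4}

In this section $\psi$ is any radiation field and $u=w+\psi$ is a symmetric solution with $\A u\in L^2$.

\subsection{Modulation}
For $\theta\in\R$, $\lambda>0$ and $z,v\in\R^2\times\{0\}$, write
\[
Z^\flat(x)=e^{i\Gamma}Z_\lambda(y),\qquad y=x-z,\qquad\Gamma=\theta+v\cdot y.
\]
Let $a^-(x)=a(-x)$, $R_1=\delta^{-\ep}r_0$ and $R_2=\delta^{-2\ep}r_0$. Set
\[
B=W^\flat,\quad U=B+B^-,\quad V=\chi(x/R_2)U,\quad g=w-V,\quad h=u-U.
\]
Thus $h=g+\psi$ for $|x|\leq R_2$. With $\chi_1(y)=\chi(\delta^{1+\ep}y)$, we impose
\begin{equation}\label{orth}
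\langle h,Z^\flat\rangle=0\quad\text{for }Z\in\mathcal Z=\{\chi_1W,\ i\chi_1\Lambda W,\ i\chi_1\partial_lW,\ \chi\partial_lW\ :\ l=1,2\}.
\end{equation}
We also define $a_\pm(h)=\lambda^{-2}\langle h,(i\chi_1Y_\mp)^\flat\rangle$. We work in the region
\begin{equation}\label{rough}
\Big|\frac\lambda{\lambda_0}-1\Big|+\Big|\frac{|z|}{r_0}-1\Big|<\frac1{100},\qquad|v|<\frac{2\ell_0}{r_0},\qquad\|\nabla g\|_2^2<\e.
\end{equation}
In stage units, \eqref{rough} and \eqref{rad2} give
\begin{equation}\label{hloc}
|v|+\|\nabla h\|_{L^2(|x|\leq R_2)}+\|h\|_{L^{2^*}(|x|\leq R_2)}\ls\e^{1/2}.
\end{equation}

We have $\langle W,\Lambda W\rangle=-m_0$ and $\langle y_lW,\partial_lW\rangle=-m_0/2$. The overlaps of the two bubbles are $O(\delta)$. Hence the Jacobian of \eqref{orth} with respect to $(\theta,\lambda,z,v)$ is uniformly invertible. The parameters are locally unique, depend continuously on $(u,\psi)$, and are $C^1$ in time.

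\begin{lem}\label{mod}
Under \eqref{orth} and \eqref{rough}, in stage units,
\[
|\theta'|+|\lambda'|+|v'|\ls\e,\qquad|z'|\ls\e^{1/2},\qquad a_\pm'=\pm\nu_0\lambda^{-2}a_\pm+O(\e).
\]
\end{lem}

\begin{proof}
Put $\mu_1=\theta'-v\cdot z'+|v|^2$ and $\mu_2=z'-2v$. Then
\[
i\partial_th+\Delta h+f'(B)h=\mathcal M+\mathcal M^--\mathcal E,
\]
where
\begin{align*}
\mathcal M&=e^{i\Gamma}\big((\mu_1+v'\cdot y)W_\lambda+i\tfrac{\lambda'}\lambda(\Lambda W)_\lambda+i\mu_2\cdot\nabla W_\lambda\big),\\
\mathcal E&=f(u)-f(B)-f(B^-)-f'(B)h.
\end{align*}
On $\{x\cdot z>0\}$, \eqref{taylor} gives $|\mathcal E|\ls|B|^{p-1}|B^-|+|B|^{p-2}|h|^2$. On the other half-space we have $|\mathcal E|\ls|B^-|^{p-1}(|B|+|h|)+|h|^p$, and the $L^{2^*}$ norm of $B$ there is $O(\e^{1/2})$. Therefore $\int_{|x|\leq R_2}|\mathcal E||B|\ls\e$.

Now differentiate \eqref{orth}. Up to a sign and an error $O(\e)$, the term linear in $h$ is $\lambda^{-2}\langle h,(\LL(iZ))^\flat\rangle$. For $Z=\chi\partial_lW$ this is $O(\e^{1/2})$. For the other four functions, $iZ$ is a truncated element of the kernel. Thus $\|\LL(iZ)\|_{2_*}\ls\e^{1/2}$ and the term is $O(\e)$.

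In those four equations $\mu_2$ has coefficient $O(\e^{1/2})$, by parity and \eqref{hloc}. The remaining part of $\langle h,\partial_tZ^\flat\rangle$ is $O(\e)+o(|\mu_1|+|\lambda'|+|v'|)$. Inverting the system gives first $|\mu_2|\ls\e^{1/2}$ and then $|\mu_1|+|\lambda'|+|v'|\ls\e$. The same computation with $Z=i\chi_1Y_\mp$ gives the last assertion.
\end{proof}

We record some consequences. Let $\mathcal R=f(U)-f(B)-f(B^-)$ and
\[
\mathcal K=e^{i\Gamma}(-2iv\cdot\nabla W_\lambda+|v|^2W_\lambda),
\]
so that $E'(U)=\mathcal K+\mathcal K^--\mathcal R$. The decay of $W$ gives $\|\mathcal R\|_{2_*}\la\delta^2\e^{1/2}$ and $\|\mathcal R\|_1\ls\delta^2$. With Lemma \ref{mod} we get, for norms taken over $|x|\leq R_2$,
\begin{equation}\label{L1}
\|\partial_tU\|_1+\|E'(U)\|_1\la\delta,\qquad\|f(u)-f(U)\|_1\la\delta^2,\qquad\|h\|_1\la\delta^{-2}.
\end{equation}
Let $\tilde\chi$ be an even cut-off that equals $1$ on $|x|\leq2r_0$ and is supported in $|x|\leq 2R_2$. Then
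\begin{equation}\label{lin}
|\langle\tilde\chi E'(U),a\rangle|+|\langle\tilde\chi\, i\partial_tU,a\rangle|\la\delta\e\qquad\text{for }a=g\text{ and }a=g+\psi.
\end{equation}
Indeed, the only terms with coefficients as large as $\e^{1/2}$ are multiples of $i(\partial_lW)^\flat$ and their reflections. For these we use \eqref{orth}, \eqref{rad2} and $\|\nabla W\|_{L^{2_*}(|y|\gtrsim r_0)}\ls\ell$. The other terms are bounded directly by H\"older's inequality.

\subsection{The orbit and the phase}
Let $\chi_*=\chi(4(x-z)/r_0)$, and define
\[
\tilde z=re^{i\varphi}=\frac{\int x\chi_*|u|^2}{\int\chi_*|u|^2},\qquad\hat z=\frac{\tilde z}r,\qquad\jj=\tilde z_1v_2-\tilde z_2v_1.
\]
We introduce a corrected radial momentum $\mathcal P$ by
\begin{gather*}
X=\hat z\Big(\chi\big(4(x-\tilde z)/r_0\big)-\chi\big(4(x+\tilde z)/r_0\big)\Big),\\
\Theta=\chi(x/R_1)\big(A_XU-\hat z\cdot\nabla(B-B^-)\big),\qquad\mathcal P=P_X(u)-\langle\Theta,ih\rangle.
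\end{gather*}
Let $\vartheta$ be a logarithmic radial cut-off with $\vartheta=1$ for $|x|\leq3R_1$, $\vartheta=0$ for $|x|\geq R_2$, $|\partial_t\vartheta|\ls1/t$, and $|\nabla^l\vartheta|\ls|x|^{-l}|\log\delta|^{-1}$ for $l\geq1$. Finally, put
\[
\HH(a)=\|\nabla a\|_2^2-\langle f'(U)a,a\rangle,\qquad
\nn_l(a)=\int_{\substack{|x|\leq R_l\\|x\pm z|\geq r_0/10}}\Big(|\nabla a|^2+\frac{|a|^2}{(|x|+r_0)^2}\Big),
\]
where $l=1,2,\infty$ and $R_\infty=\infty$.

\begin{lem}\label{orbit}
Under \eqref{orth} and \eqref{rough}, in stage units,
\begin{gather}
|\tilde z-z|\la\delta,\qquad\tilde z'=2v+\tO(\delta\e^{1/2}),\qquad\mathcal P=m_0\lambda^2\hat z\cdot v+\tO(\delta\e^{1/2}),\label{o1}\\
\mathcal P'=\frac{2m_0\lambda^2\jj^2}{r^3}-(n-2)m_0\kappa\frac{\lambda^{n-2}}{r^{n-1}}+O\big(\delta\nn_1(h)+\delta^{1+2\ep}\e\big).\label{o2}
\end{gather}
Moreover, there is a function $\Xi(t)=\tO(\delta)$ such that
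\begin{equation}\label{o3}
\Xi'+m_0\lambda^2(2|v|^2-\theta')=-\tfrac12\HH(\vartheta h)+O\Big(\frac{\nn_2(h)}{|\log\delta|}+\delta^{2\ep}\e\Big).
\end{equation}
\end{lem}

\begin{proof}
\noindent{\bf Step 1.} Expand $u=B+B^-+h$ and use \eqref{hloc}. For the momentum, use also the orthogonality to $i\chi_1\partial_lW$. We find
\begin{equation}\label{locmom}
\begin{gathered}
\int\chi_*|u|^2=m_0\lambda^2+\tO(\delta),\qquad\int y\chi_*|u|^2=\tO(\delta),\\
\mathrm{Im}\int\chi_*\bar u\nabla u=m_0\lambda^2v+\tO(\delta\e^{1/2}).
\end{gathered}
\end{equation}
The last formula also holds if the cut-off is centered at $\tilde z$.

Next, $\tilde z'\int\chi_*|u|^2=\int(x-\tilde z)\partial_t(\chi_*|u|^2)$. On the support of $\nabla\chi_*$ the integral of $|\nabla u|^2+\delta^2|u|^2$ is $O(\e)$. By the continuity equation, the right-hand side therefore equals $2\,\mathrm{Im}\int\chi_*\bar u\nabla u+O(\e/\delta)$, and $\e/\delta\leq\delta\e^{1/2}$.

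Near $z$ we have $\Theta=2\hat z\cdot\nabla B^-$. It follows that
\begin{equation}\label{Theta}
|\nabla^l\Theta|\ls(|x|+r_0)^{1-n-l},\qquad|\Theta|\ls\delta\e,\qquad|\partial_t\Theta|\la\delta^4\e.
\end{equation}
By \eqref{L1}, $|\langle\Theta,ih\rangle|\la\e/\delta$. This proves \eqref{o1}.

\smallskip
\noindent{\bf Step 2.} We use \eqref{virial} for the field $X$. By \eqref{locmom} and \eqref{o1},
\[
P_{\partial_tX}(u)=m_0\lambda^2\hat z'\cdot v+\tO(\delta^2\e)=2m_0\lambda^2\jj^2r^{-3}+\tO(\delta^2\e).
\]
The derivatives of $X$ are supported away from the bubbles, so
\[
S_X(u)=S_X(U)+S_X'(U)h+O(\delta\nn_1(h)+\delta^2\e).
\]

By \eqref{L1}, up to $\tO(\delta^2\e)$, the term $S_X(U)$ is twice the pairing of $\hat z\cdot\nabla B$ with $E'(U)$ over the ball $|y|\leq r_0/2$. In that ball,
\[
E'(U)=\mathcal K-f'(B)B^-+O(|B|^{p-2}\e^2+\delta\e^{3/2}).
\]
The term $\mathcal K$ gives an odd integrand, and the error gives $O(\delta^2\e)$. Since $f'(B)\nabla B=\nabla f(B)$, an integration by parts yields
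\[
S_X(U)=2\,\mathrm{Re}\int_{|y|\leq r_0/2}f(B)\,\hat z\cdot\nabla\overline{B^-}+\tO(\delta^2\e)=-(n-2)m_0\kappa\frac{\lambda^{n-2}}{r^{n-1}}+\tO(\delta^2\e).
\]

For the linear term we have $S_X'(U)h=\langle A_X\Delta U-\Delta A_XU,h\rangle+\tO(\delta^2\e)$. The operator $A_X-\hat z\cdot\nabla$ vanishes near $z$, and $|\nabla^l\Delta B|\la\delta|y|^{-n-l}$ for $r_0/10\leq|y|\leq3R_1$. Hence
\[
S_X'(U)h=\langle-\Delta\Theta,h\rangle+O(\delta^{1+2\ep}\e).
\]
The largest error here comes from the cut-off in $\Theta$; it is $O(R_1^{-n/2}\e^{1/2})$. On the other hand,
\[
i\partial_th=-\Delta h+E'(U)-i\partial_tU-(f(u)-f(U)).
\]
Thus \eqref{L1} and \eqref{Theta} give $\frac d{dt}\langle\Theta,ih\rangle=\langle-\Delta\Theta,h\rangle+\tO(\delta^2\e)$. The linear terms cancel in $\mathcal P'$, and \eqref{o2} follows.

\smallskip
\noindent{\bf Step 3.} Now apply \eqref{virial} to the field $\vartheta^2x$. Both $S_{\vartheta^2x}(u)$ and $\langle E'(u),\vartheta^2u\rangle$ equal $\int\vartheta^2(|\nabla u|^2-|u|^{p+1})$, up to terms containing derivatives of $\vartheta$. Those terms are bounded by the error in \eqref{o3}, because $\int_{|x|\geq R_1}(|\nabla U|^2+|U|^2|x|^{-2})\ls\delta^{4\ep}\e$. Up to the same error, therefore,
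\begin{align*}
\frac d{dt}P_{\vartheta^2x}(u)=\langle i\partial_tu,\vartheta^2u\rangle
&=\langle i\partial_tU,\vartheta^2U\rangle+\frac d{dt}\langle ih,\vartheta^2U\rangle\\
&\quad+\langle i\partial_tU+E'(U),\vartheta^2h\rangle+\langle E'(u)-E'(U),\vartheta^2h\rangle.
\end{align*}
By Lemma \ref{mod}, the first term is $2m_0\lambda^2(v\cdot z'-\theta')+\tO(\delta\e)$. The third is $\tO(\delta\e)$ by \eqref{lin}. By \eqref{taylor}, the fourth is $\HH(\vartheta h)-\int|\nabla\vartheta|^2|h|^2+O(\delta^2\e)$. Finally, \eqref{o1} gives
\[
\lambda^2v\cdot z'=2\lambda^2|v|^2+\big(\lambda^2v\cdot(z-\tilde z)\big)'+\tO(\delta\e).
\]
So \eqref{o3} holds with
\[
2\Xi=\langle ih,\vartheta^2U\rangle-P_{\vartheta^2x}(u)+2m_0\lambda^2v\cdot(z-\tilde z).
\]
By \eqref{hloc}, each of these terms is $\tO(\delta^{-1}\e^{1/2})=\tO(\delta)$.
\end{proof}

\subsection{Conserved quantities and coercivity}

\begin{lem}\label{expand}
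Under \eqref{orth} and \eqref{rough}, in stage units,
\begin{gather*}
M(w)=m_0\lambda^2+M(g)+\tO(\delta),\qquad L(w)=m_0\lambda^2\jj+L(g)+\tO(\delta\ell),\\
E(w)=2E(W)+m_0\lambda^2|v|^2-m_0\kappa(\lambda/r)^{n-2}+\tfrac12\HH(g)+O(\delta^{2\ep}\e).
\end{gather*}
In addition, every symmetric $a\in\dot H^1$ satisfies
\begin{equation}\label{coer}
c\big(|\log\delta|^{-2}\|\nabla a\|_2^2+\nn_\infty(a)\big)\leq\HH(a)+C\sum_\pm a_\pm(a)^2+C\sum_{Z\in\mathcal Z}\langle a,Z^\flat\rangle^2.
\end{equation}
\end{lem}

\begin{proof}
In $M(V)$ and $L(V)$, the overlap and truncation terms are $\tO(\ell^2)$. Also $|\langle V,g\rangle|\la\e^{1/2}$. The function $\A B$ is a combination of the $i(\partial_lW)^\flat$ with coefficients $O(\delta^{-1})$, plus $O(|x||v||B|)$. As in \eqref{lin}, it follows that $|\langle\A V,g\rangle|\la\delta\ell$.

For the energy, $E(B)=E(W)+\frac12m_0\lambda^2|v|^2$. Expanding $F(U)$ on each half-space gives
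\[
E(U)=2E(B)-\langle f(B),B^-\rangle+\tO(\delta\e),\qquad\langle f(B),B^-\rangle=m_0\kappa(\lambda/r)^{n-2}+\tO(\delta\e).
\]
Truncation changes the energy by $O(R_2^{2-n})$, and $\|E'(V)-\chi(x/R_2)E'(U)\|_{2_*}\ls R_2^{-(n-2)/2}$. With \eqref{lin} this gives $\langle E'(V),g\rangle=O(\delta^{2\ep}\e)$. The quadratic term is $\frac12\HH(g)+O(\delta^2\e)$, and the remainder is $O(\|g\|_{2^*}^{p+1})=O(\delta^2\e)$.

To prove \eqref{coer}, write $a=a^\perp+a^0$. Here $a^0$ is a symmetric combination of the kernel elements $iW,\Lambda W,\partial_1W,\partial_2W$, placed at $\pm z$ with scale $\lambda$ and phase $\theta$. We choose it so that the last sum in \eqref{coer1} vanishes for $a^\perp$ at each bubble. Pairing with $\chi_1W$, $i\chi_1\Lambda W$ and $\chi\partial_lW$ shows that the coefficients of $a^0$ are
\[
O\Big(|\log\delta|\,\|\nabla a^\perp\|_2+\sum_{Z\in\mathcal Z}|\langle a,Z^\flat\rangle|\Big),
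\]
since $\|\chi_1W\|_{2_*}\ls|\log\delta|$.

Up to $O(\delta)$ in $L^{n/2}$, $f'(U)$ is the sum of the potentials of the two bubbles with $v=0$. Hence $\HH(a)=\HH(a^\perp)+O(\delta\|\nabla a\|_2^2)$. Likewise $\nn_\infty(a^0)+a_\pm(a^0)^2=O(\delta\|\nabla a\|_2^2)$.

Finally, localize $a^\perp$ by a quadratic partition of unity that varies logarithmically on $\delta^{-1/2}\leq|x\pm z|\leq r_0/10$. By Hardy's inequality the localization error is $o(\|\nabla a^\perp\|_2^2)$. The potential is small outside the two balls, and \eqref{coer1} applies inside them. Thus $c\|\nabla a^\perp\|_2^2\leq\HH(a^\perp)+C\sum a_\pm(a^\perp)^2$, and \eqref{coer} follows.
\end{proof}

\subsection{The initial data and the stopping time}\label{stop}
In the original units, put
\[
\rho_1=\frac r{r_0}-1,\qquad\rho_2=\frac{r_0\mathcal P}{L_0},\qquad\rho_\pm=\sqrt{n-4}\,\rho_1\pm\rho_2.
\]
Let $\B(t)$ be the largest of the numbers
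\begin{equation}\label{boot}
\frac{\|\nabla g\|_2^2}{\delta^\ep\e},\quad\frac{\|g\|_2^2}{\delta^\ep\lambda_0^2},\quad\frac{\||\A|^{1/2}g\|_2^2}{L_0},\quad\frac{|\lambda/\lambda_0-1|}{\delta^\ep},\quad\frac{|\jj/\ell_0-1|}{\delta^\ep},\quad\frac{|\rho_\pm|}{\delta^{3\ep/4}},\quad\frac{|a_\pm(h)|}{\delta^\ep\e^{1/2}}.
\end{equation}
While $\B\leq3$, the solution stays away from the boundary of \eqref{rough}, by \eqref{o1}. It is the sum of two bubbles and a function that is small in $\dot H^1$. So the local theory continues it for a time $\approx\lambda_0^2$, with $\|\nabla u\|_{L^2L^{2^*}}\ls1$ on that interval. Lemma \ref{orbit} and \eqref{ref} give
\begin{equation}\label{ode}
\begin{gathered}
\rho_1'=\Omega\big(\rho_2+O(\delta^{3\ep/2})\big),\qquad\varphi'=\Omega\big(\jj/\ell_0-2\rho_1+O(\delta^{3\ep/2})\big),\\
\rho_2'=\Omega\Big((n-4)\rho_1+O\Big(\Big|\frac\lambda{\lambda_0}-1\Big|+\Big|\frac\jj{\ell_0}-1\Big|+\frac{\nn_1(h)}\e+\delta^{3\ep/2}\Big)\Big).
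\end{gathered}
\end{equation}

Let $\mathbf b=(\delta^{-3\ep/4}\rho_+,\ \delta^{-\ep}\e^{-1/2}a_+)$ be the normalized unstable coordinates. For $\mathbf c\in[-1,1]^2$ we take $u(t_{\rm in})=w_{\rm in}+\psi(t_{\rm in})$, where
\[
w_{\rm in}=V+\frac{c_2\delta^\ep\e^{1/2}}{2\langle Y_+,iY_-\rangle}\Big((\chi_1Y_+)^\flat+\big((\chi_1Y_+)^\flat\big)^-\Big).
\]
The parameters in this formula are
\[
\theta=0,\quad\lambda=\lambda_0,\quad z=r_0\Big(1+\frac{c_1\delta^{3\ep/4}}{4\sqrt{n-4}},0\Big),\quad v=\Big(\frac{c_1\delta^{3\ep/4}\ell_0}{4r_0},\frac{\ell_0}{|z|}\Big).
\]
The function $Y_+$ is radial and is orthogonal to $i\ker\LL$. So, by \eqref{rad2}, imposing \eqref{orth} changes these parameters by $\tO(\delta\e^{1/2})$ in stage units. Consequently $\mathbf b(t_{\rm in})=\mathbf c/2+o(1)$, and the other entries of \eqref{boot} are $o(1)$ at $t_{\rm in}$.

Let $\overline\B(t)=\sup_{[t_{\rm in},t]}\B$, continued by the value $3$ once that value is reached. Define
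\begin{equation}\label{tstar}
t_*=t_{\rm in}+\int_{t_{\rm in}}^{t_0}\chi\big(\overline\B(t)\big)\,dt.
\end{equation}
Since $\overline\B$ is continuous and non-decreasing, $\overline\B(t_*)\leq2$, and $\overline\B(t_*)<1$ implies $t_*=t_0$. Unlike a first exit time, $t_*$ depends continuously on $\mathbf c$ and on the sources.

\section{Interaction with the radiation}\label{s5}

Throughout this section $u$ is the solution defined in Section \ref{stop}. We write $I=I_j\cap[t_{\rm in},t_*]$ and use the units of stage $j$.

\subsection{Estimates away from the bubbles}

\begin{lem}\label{crude}
We have $\|\nabla w\|_{L^2(I;L^{2^*})}+\|\A w\|_{L^\infty(I;L^2)}\ls\delta^{-C}$.
\end{lem}

\begin{proof}
Summing the local bounds over unit time intervals gives $\|\nabla u\|_{L^2(I;L^{2^*})}\ls T^{1/2}$. The Strichartz estimate controls $\nabla\psi$.

Next, apply $\A$ to \eqref{weq}, and use the Strichartz estimate on the whole of $[t_{\rm in},t]$ in the original units. For $|x|\leq2R_2$ we use $|\A f(u)|\ls R_2|u|^{p-1}|\nabla u|$. For $|x|\geq2R_2$ we use $|\A f(u)|\ls|u|^{p-1}(|\A w|+|\A\psi|)$. In this region $\|u\|_{2^*}$ is small, so the term with $\A w$ is absorbed. The term with $\ps$ is bounded in $L^2L^{2_*}$, and the term with $\pl$ is bounded in $L^1L^2$ by \eqref{sep}. Each stage $i\leq j$ contributes $O(\lambda_0(2^i)\delta_i^{-C})$, and these numbers sum geometrically.
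\end{proof}

Let $R=2\max_{I_j}R_2$, $R_*=10^\gamma R$ and $\sigma=\frac{n+2}2$. Note that $R_*\la\delta^{-1}$ and $NR_*\la\ell^{1/2}$. By \eqref{rough} and \eqref{rad2},
\begin{equation}\label{core}
\|f(u)-f(B)-f(B^-)\|_{L^1(|x|\leq R_*)}\la\delta^2,\qquad\|f(u)\|_{L^1(|x|\leq R_*)}\ls1.
\end{equation}
For $\delta^\gamma\leq\beta\leq1$, let $\T a(x)=\beta^{-1/2}\big(a(x)-a(e^{i\beta}\zeta,x_3,\dots,x_n)\big)$. The next result says that the non-radial part of the nonlinearity has the decay predicted by the quadrupole field of the pair.

\begin{prop}\label{ext}
For each such $\beta$ we can write $\T f(u)=F_1+F_2$, where $\|F_2(t)\|_2\ls\delta^{\gamma^2/4}$ and
\[
\|F_1(t)\|_{L^{2_*}(|x|\geq\varrho)}\la(N\varrho)^{-\sigma}\min\big(\delta^2A+b(t),\ (N\varrho)^{-2}b(t)\big)
\]
for $t\in I$ and $R_*\leq\varrho\leq1/N$. The function $b$ satisfies $\|b\|_{L^2(I)}^2\la\delta^3\ell$, uniformly in $\beta$.
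\end{prop}

\begin{proof}
We treat two cases together:
\[
(\T_0,\sigma_0,A_0)=\big(\mathrm{Id},\tfrac{n-2}2,N^{(n-2)/2}\big),\qquad(\T_2,\sigma_2,A_2)=(\T,\sigma,A).
\]
Let $\us=w+\ps$. Since $V=0$ for $|x|\geq R$, we have $\|\us\|_{L^{2^*}(|x|\geq R)}^{p-1}\ls\delta^2$. The inequality $|f(a)-f(b)|\ls(|a|+|b|)^{p-1}|a-b|$ lets us write $\T_lf(u)=F_1+F_2$, with
\begin{equation}\label{F1}
\|F_1\|_{L^{2_*}(|x|\geq\varrho)}\ls\|\us\|_{L^{2^*}(|x|\geq\varrho)}^{p-1}\|\T_l\us\|_{L^{2^*}(|x|\geq\varrho)},
\end{equation}
and with $F_2$ dominated by the products that contain $\pl$. By \eqref{sep}, $\|F_2\|_2\ls\beta^{-1/2}\delta^{\gamma^2/3}$. This term is negligible in the rest of the proof.

For $0\leq q\leq\gamma$ put
\[
\NN_l^q(t)=\sup_{10^qR\leq\varrho\leq1/N}(N\varrho)^{\sigma_l}\|\T_l\us(t)\|_{L^{2^*}(|x|\geq\varrho)}.
\]

\noindent{\bf Claim.} There are functions $b_0,b_2$ with $\|b_0\|_{L^2(I)}^2\la1$ and $\|b_2\|_{L^2(I)}^2\la\ell$ such that
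\begin{equation}\label{iter}
\NN_l^{q+1}(t)\la A_l+b_l(t)+\delta^2\int_I\frac{\NN_l^q(s)}{|t-s|+\delta^{2\gamma}}\,ds.
\end{equation}

The contribution of $\ps$ is covered by \eqref{rad1}, since $A\leq A_0$. By Lemma \ref{crude}, $(1-P_{\leq\delta^{-\gamma}})\T_lw$ is negligible in $L^2L^{2^*}$.

Fix $\varrho\in[10^{q+1}R,1/N]$ and let $k_0=\delta^{-\ep}/\varrho$. Split the remaining frequencies smoothly into the ball $|\xi|\ls k_0$ and $O(|\log\delta|)$ pieces, each lying in a narrow cone and in a dyadic annulus $|\xi|\approx k'\geq k_0$. Split also $\{|x|\geq\varrho\}$ into finitely many narrow cones. For each pair of pieces we apply Duhamel's formula for \eqref{weq}, starting from an endpoint $t_e$ of $I$ that is chosen below.

Three contributions are acceptable for either choice of $t_e$.
\begin{itemize}
\item The free evolution of $\T_lg(t_e)$ goes into $b_l$. Indeed $\|g\|_2\ls1$ and $\|\T g\|_2^2\ls\||\A|^{1/2}g\|_2^2\ls\ell$.
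\item By \eqref{disp}, the source $G^*$ gives $\tO(A)$ plus a term that goes into $b_l$.
\item By \eqref{disp} and \eqref{F1}, the part of $F_1$ in $|y|\geq\varrho/10$ gives the integral in \eqref{iter}.
\end{itemize}
There remain the datum $\T_lV(t_e)$ and the source $F_{\rm in}=\one_{|y|\leq\varrho/10}\T_lf(u)$. Both are supported in $|y|\leq\varrho/10$.

Consider first a piece with $|\xi|\approx k'\geq k_0$. If $x\cdot\xi\geq-|x||\xi|/10$ on the two cones, we take the right endpoint. Otherwise $x\cdot\xi\leq|x||\xi|/10$ on the cones, and we take the left endpoint. For $s$ between $t$ and $t_e$ we then have
\[
|x-y+2(s-t)\xi|\gtrsim|x|+k'|s-t|.
\]
By non-stationary phase, the kernel of the localized propagator is $O\big((k')^n(k'|x|+(k')^2|s-t|)^{-m}\big)$ for every $m$. Since $k'\varrho\geq\delta^{-\ep}$, this contribution is negligible.

For the ball $|\xi|\ls k_0$ we take either endpoint and use
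\[
\|P_{\leq k_0}a\|_{2_*}\ls k_0^{\sigma_l}\int|y|^l|a|\,dy.
\]
For $l=2$ this requires $a$ to be even with mean zero, which holds for any radial truncation of $\T f(u)$. For an even function $a$, moving $\T$ onto the convolution kernel shows that $P_{\leq k_0}\T a$ obeys the same bound, uniformly in $\beta$. We use this last form, with \eqref{core}, on $|y|\leq10^qR$. On the remaining dyadic annuli we use H\"older's inequality and \eqref{F1}. This gives
\[
(N\varrho)^{\sigma_l}\|P_{\leq k_0}F_{\rm in}(s)\|_{2_*}\la N^{\sigma_l}R^l+\delta^2\NN_l^q(s).
\]
Since $N^{\sigma_l}R^l\la A_l$, \eqref{disp} shows that this is acceptable. In the same way the datum contributes $\tO(N^{\sigma_l}R^lk_0^2\|V\|_1)=\tO(A_l)$, because $\|V\|_1\ls R^2$. The claim is proved.

\smallskip
Including its prefactor, the integral operator in \eqref{iter} has norm at most $\delta$ on $L^\infty(I)$ and on $L^2(I)$. Also $\NN_l^0\ls\delta^{-\gamma/2}$. After $\gamma$ iterations we obtain $\NN_l^\gamma\la A_l+b_l$, with new functions $b_l$ that obey the same bounds. By \eqref{F1},
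\[
(N\varrho)^{\sigma}\|F_1\|_{L^{2_*}(|x|\geq\varrho)}\la\min\big(\delta^2,\ (N\varrho)^{-2}(N^2+b_0^{p-1})\big)(A+b_2).
\]
The proposition follows with $b=\delta^2b_2+(N^2+b_0^{p-1})A$. Indeed, $\|b_0^{p-1}\|_{L^2(I)}\la T^{1/2}T^{-2/(n-2)}\leq N^2T^{1/2}$, and $N^4A^2T=\delta^3\ell$.
\end{proof}

Suppose that $\|\phi\|_{2^*}\leq1$, and that $|\phi(x)|\la N^{(n-2)/2}(N|x|)^l$ for $|x|\leq1/K$. Summing over dyadic annuli, we obtain
\begin{equation}\label{multi}
\int_{|x|\geq R_*}|\phi||F_1|\la\begin{cases}\delta^2A+b(t),&l=2,\\ b(t),&l=4.\end{cases}
\end{equation}
For $\beta=\frac12$, the operator $\T$ acts on each of the modes $\pm2,4$ as a non-zero constant. So these estimates apply to $\Pi_mf(u)$ for those modes.

\begin{coro}\label{split}
Let $m\in\{-2,2,4\}$.
\begin{itemize}
\item[(i)] If $\phi$ has mode $m$, then
\begin{equation}\label{rec}
|\langle\phi,f(u(t))\rangle|\la(A+b(t))\|\phi\|_*+b(t)\|\phi\|_{2^*}+\delta^{\gamma^2/4}\|\phi\|_2.
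\end{equation}
\item[(ii)] For $K'\in\{K,2K\}$ we have $P_{\leq K'}\Pi_mf(u)=G'+G''+G'''$ on $I$, where
\[
\sup_t\|\langle Nx\rangle G'\|_1\la\ell,\qquad\|G''\|_{L^2L^{2_*}}^2\la\delta^3\ell,\qquad\sup_t\|G'''\|_2\ls\delta^{\gamma^2/4}.
\]
Each term has mode $m$ and spectrum in $|\xi|\leq2K'$. If $f(u)$ is replaced by $\one_{|x|\leq\delta^{-\gamma}}f(u)$, one can take $G'''=0$.
\end{itemize}
\end{coro}

\begin{proof}
By \eqref{core} and Proposition \ref{ext},
\[
N^2\int_{|x|\leq1/N}|x|^2|\Pi_mf(u)|\la\ell+N^{-(n-2)/2}b(t).
\]
Outside this ball, $\Pi_mf(u)$ is $\tO(b(t))$ in $L^{2_*}$, apart from the term $F_2$. Since $|\phi(x)|\leq|x|^2\|\nabla^2\phi\|_\infty$, we get (i).

The displayed quantity also bounds the weighted $L^1$ norm of $P_{\leq K'}(\one_{|x|\leq1/N}\Pi_mf(u))$, up to a factor $\delta^{-C\ep}$. We put this function into $G'$ when $b(t)\leq\ell N^{(n-2)/2}$. At other times we put it into $G''$, where it has norm $\tO(b(t))$. The exterior parts of $F_1$ and $F_2$ go into $G''$ and $G'''$ respectively. On $|x|\leq\delta^{-\gamma}$, the term $F_2$ is negligible in $L^{2_*}$ as well.
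\end{proof}

\subsection{The choice of the sources}\label{choice}
For $t\in I_j$ and $m=2,4$, the numbers $m\Omega(t)/N^2$ lie in a fixed compact subset of $(0,\infty)$. Let $\varpi\in C_c^\infty(0,\infty)$ equal $1$ near that set, and put $\mathsf k(\tau)=\frac1{2\pi}\int e^{-i\tau s}\varpi(s)\,ds$.

For $m=2,4$, let $\Phi_m^0$ have Fourier transform equal to a constant times $(\xi_1+i\xi_2)^m|\xi|^{2-n-2m}\varpi(|\xi|^2)$. Expanding $e^{ix\cdot\xi}$, we can choose the constant so that
\[
e^{i\tau\Delta}\Phi_m^0(x)=\zeta^m\big(\mathsf k(\tau)+O(|x|^2\langle\tau\rangle^{-2})\big),\qquad|x|\leq1.
\]
Set $\Phi_m=N^n\Phi_m^0(N\cdot)$. For $\tau\in I$, define
\[
s_m(\tau)=\int_I\big(f(u(t)),e^{i(t-\tau)\Delta}\Phi_m\big)\,dt,\qquad
y_m(\tau)=\frac{e^{-i(\theta-m\varphi)}s_m}{2q_0\lambda_0^{(n-2)/2}N^{n-2}(Nr_0)^m}.
\]
The denominator is comparable to $N^{n-2}\ell^{m/2}$.

\begin{lem}\label{signal}
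We have $|y_2-1|+|y_4-1|\leq\frac1{10}$ on $I$, outside a set of measure $\tO(\delta^2T)$.
\end{lem}

\begin{proof}
By \eqref{core}, the region $|x|\leq R_*$ contributes to $s_m(\tau)$ the quantity
\[
2q_0N^n\int_I\lambda^{(n-2)/2}(Nr)^me^{i(\theta-m\varphi)(t)}\,\overline{\mathsf k(N^2(t-\tau))}\,dt+o(N^{n-2}\ell^{m/2}).
\]
By Lemma \ref{mod} and \eqref{ode}, $(\theta-m\varphi)'=-m\Omega(1+o(1))$. Fourier inversion shows that this region contributes $1+o(1)$ to $y_m$, unless $\tau$ is within $\delta^{-1}N^{-2}\leq\delta^2T$ of an endpoint of $I$.

For $|x|\geq R_*$ we use \eqref{bern} and \eqref{multi}, together with $\|e^{it\Delta}\Phi_m\|_{2^*}\ls N^{\sigma}\langle N^2t\rangle^{-1}$. The term $\delta^2A$ occurs only for $m=2$, and it contributes $\tO(\delta)$ to $y_2$. By Young's inequality, the term $b$ contributes to $y_m$ a function whose squared $L^2(I)$ norm is
\[
\tO\Big(\frac{\delta^3\ell}{N^{n-2}\ell^4}\Big)=\tO(\delta^2T).
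\]
We conclude by Chebyshev's inequality.
\end{proof}

Fix real functions $\Upsilon_1,\Upsilon_2\in C_c^\infty(\C^2)$ such that, for $|y_2-1|+|y_4-1|\leq\frac15$,
\[
\Upsilon_1=2\arg y_2-\arg y_4,\qquad\Upsilon_2=\tfrac12(\arg y_4-\arg y_2).
\]
We take $\Upsilon_1$ to depend only on $|y_2|$, $|y_4|$ and $y_2^2\bar y_4$. Then it is invariant under $y_m\mapsto e^{im\beta}y_m$ on all of $\C^2$. Regard
\[
\G(\tau,s_2,s_4)=-M_0'(\tau)\Upsilon_1(y_2,y_4)-L_0'(\tau)\Upsilon_2(y_2,y_4)
\]
as a function of $\tau$ and of the $s_m$, and let $d_m\G$ be its real differential in $s_m$. Define $h_m(\tau)\in\C$ by
\begin{equation}\label{hm}
\mathrm{Re}(\overline{h_m}\,a)=d_m\G[ia]\qquad\text{for all }a\in\C.
\end{equation}
By \eqref{num1}, $|h_m|\ls(TN^{n-2}\ell^2)^{-1}=\ell/\delta$.

We now define new sources. Let $\mathsf P=P_{\leq K}(\Pi_2+\Pi_{-2})$ and
\[
G_j=\one_I\,\mathsf P\big(\one_{|x|\leq\delta^{-\gamma}}f(u)\big).
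\]
Let $\widehat G_j^1$ be the point of $\X_j$ nearest to $G_j$ in the uniformly convex space $L^2(I_j;L^{2_*})$. Set
\begin{equation}\label{new}
\widehat G_j^2=G_j-\widehat G_j^1,\qquad\widehat H_j=\tfrac12\mathsf P\widehat G_j^1+\one_I\,(h_2\Phi_2+h_4\Phi_4).
\end{equation}
By Corollary \ref{split}(ii) and the bound on $h_m$, we have $\widehat G_j^2\in\Y_j$ and $\widehat H_j\in C_0\X_j$.

\begin{defi}
The radiation field is self-consistent if $(H_j,G_j^1,G_j^2)=(\widehat H_j,\widehat G_j^1,\widehat G_j^2)$ for every $j$.
\end{defi}

For the rest of this section we assume that the field is self-consistent.

\begin{lem}\label{ang}
On $I$ we have $\||\A|^{1/2}g\|_2^2\ls\delta^{3\ep}\ell$.
\end{lem}

\begin{proof}
Let $\mathsf Q_j$ be the joint spectral projection of $(\A,-\Delta)$ onto
\[
0<|m|\leq\delta^{-\gamma},\qquad|\xi|^2\leq K^2|m|/2.
\]
The frequencies $|\xi|^2>K^2|m|/2$ contribute at most $2K^{-2}\|\nabla g\|_2^2\ls\delta^{3\ep}\ell$. The modes $|m|>\delta^{-\gamma}$ are negligible by Lemma \ref{crude}. It remains to estimate $|\A|^{1/2}\mathsf Q_jg$.

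By duality and \eqref{bern}, $\||\A|^{1/2}\mathsf Q_jV\|_2^2\la N^n\ell^2\|V\|_1^2\la\delta\ell$. The same holds for $w_{\rm in}$ in the first stage. In the original units $\mathsf Q_j\leq\mathsf Q_i$ for $i\leq j$. By \eqref{weq} and geometric summation over the stages, it is therefore enough to prove
\[
\big\||\A|^{1/2}\mathsf Q_j\D\big(\one_J(f(u)-G_j+\tfrac12G_j^2)\big)\big\|_2^2\la\delta\ell
\]
for every interval $J\subset I$.

The term $G_j^2$ is acceptable by Lemma \ref{decay}. In the modes $\pm2$, only the part of $f(u)$ in $|x|>\delta^{-\gamma}$ survives, and Proposition \ref{ext} applies to it.

Consider next a dyadic block $\bar m\leq|m|<2\bar m$ with $\bar m\geq4$, and take $\beta=1/\bar m$. On this block $|\A|^{1/2}$ and $\T$ define equivalent norms. We pair $\T f(u)$ with $\phi(t)=e^{it\Delta}\phi_0$, where $\phi_0$ lies in the block and in the range of $\mathsf Q_j$, and $\|\phi_0\|_2=1$. Summing \eqref{bern} over the block gives
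\[
|\phi(t,x)|\ls\bar m^{-1}K^{(n-2)/2}(K|x|)^4\|\phi(t)\|_{2^*},\qquad|x|\leq1/K.
\]
By \eqref{core}, \eqref{multi} and the Strichartz estimate, the pairing is
\[
\tO\big(N^{(n-2)/2}\ell^2T^{1/2}+\|b\|_{L^2}\big)=\tO\big((\delta\ell)^{1/2}\big).
\]
There are $O(|\log\delta|)$ blocks, so the proof is complete.
\end{proof}

\subsection{Balance of mass, angular momentum and energy}
From now on $Q$ denotes one of the operators $1$, $\A$ and $-\Delta$. We call a quantity \emph{admissible for stage $j$} if, in the units of that stage, it is $\tO(\delta\ell)$ when $Q=1$ or $Q=\A$, and $\tO(\delta\e)$ when $Q=-\Delta$. Recall that $\e=N^2\ell$.

\begin{lem}\label{pair}
Let $\delta_j^\gamma\leq\omega\leq\delta_j^{-\gamma}$. Let $J\subset I_i$ and $J'\subset I_j$ be intervals with disjoint interiors. Suppose that $G\in\X_i$, or that $G\in\Y_i$ and $i\geq j$. Suppose that $G'\in\X_j\cup\Y_j$ or $G'=\one_If(u)$. Then $\langle Q\D(\one_JG),\D(\one_{J'}G')\rangle$ is admissible for stage $j$.
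\end{lem}

\begin{proof}
On sources of stage $i$, the operator $\A$ is bounded, and $-\Delta$ costs a factor $\tO(N^2/\omega)$. It therefore suffices to prove the bound $\tO(\min(1,\omega)\delta\ell)$ for $Q=1$.

Each of the three types of $G'$ satisfies \eqref{rec}, with $\|b\|_{L^2}^2\la\delta^2\ell$. If $G\in\X_i$, Lemma \ref{decay}(ii) bounds the pairing, up to a negligible term, by
\begin{align*}
&\min(1,\omega)\int_{J'}\Big((A+b)A\langle N^2\tau\rangle^{-2}+bA\langle N^2\tau\rangle^{-1/3}\Big)dt\\
&\qquad\la\min(1,\omega)\Big(A^2N^{-2}+\|b\|_{L^2}AT^{1/2}(N^2T)^{-1/3}\Big).
\end{align*}
By \eqref{num2} this is $\tO(\min(1,\omega)\delta\ell)$.

Now let $G\in\Y_i$ with $i\geq j$. If $G'\in\Y_j$, Lemma \ref{decay}(i) gives $\tO(\delta^2\ell)$. If $G'\in\X_j$, we apply the first case with the roles exchanged. It gives $\tO(\omega^{-1}\delta\ell)$ in the units of stage $i$, which is $\tO(\delta\ell)$ in the units of stage $j$. Finally, $f(u)$ may be replaced by $P_{\leq2K}(\Pi_{-2}+\Pi_2+\Pi_4)f(u)$. Corollary \ref{split}(ii) reduces this to the previous two cases, since doubling the spectrum does not affect their proofs.
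\end{proof}

\begin{prop}\label{balance}
In the original units, for $t\in[t_{\rm in},t_*]$,
\begin{gather*}
M(w(t))=M_0(t)\big(1+O(\delta^{1/2})\big),\qquad L(w(t))=L_0(t)\big(1+O(\delta^{1/2})\big),\\
E(w(t))-E(w_{\rm in})=\int_{t_{\rm in}}^t\big(\varphi'L_0'-\theta'M_0'\big)\,ds+O(\delta^{1/2}\e).
\end{gather*}
\end{prop}

\begin{proof}
A sum of errors, one admissible for each stage up to time $t$, is within the stated bounds. Such errors will be discarded.

\smallskip
\noindent{\bf Step 1. An exact identity.} Let $J_j=I_j\cap[t_{\rm in},t]$ and
\[
D_j=\D(\one_{J_j}f(u)),\qquad S_j=\D(\one_{J_j}G^*),\qquad D=\sum D_j,\qquad S=\sum S_j.
\]
Write $\tilde a(s)=e^{-is\Delta}a(s)$. Between $t_{\rm in}$ and $t$, the increments of $\tilde u$ and $\tilde\psi$ are $D$ and $S$. Expanding $w=u-\psi$ gives
\begin{equation}\label{exact}
\frac12\Big[\langle Qw,w\rangle-\langle Qu,u\rangle\Big]_{t_{\rm in}}^t=-\langle Q\tilde\psi(t),D\rangle+\frac12\langle QS,S\rangle-\langle Q\tilde w(t_{\rm in}),S\rangle.
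\end{equation}
For $Q=1$ and $Q=\A$, the left-hand side is the increment of $M(w)$ and of $L(w)$. For $Q=-\Delta$ it is the increment of $E(w)-\int(F(u)-F(w))$.

Let us show that this last integral can be dropped. We have $|F(u)-F(w)-F(\psi)|\ls|w|^p|\psi|+|w||\psi|^p$. Write $w=V+g$. We use \eqref{rad2} for the products with $V$, H\"older's inequality for those of $g$ with $\ps$, and \eqref{sep} for those of $g$ with $\pl$. The integral of the right-hand side is then $\tO(\delta\e)$ at each time.

Next, use the units of the stage containing $t$. By \eqref{rad0}, the function $a=\psi(t)-\psi(t_{\rm in})$ satisfies $\|a\|_{2^*}\la\delta\e^{1/2}$ and $\|a\|_2\ls\delta^{-C}$. Here we used that the increment of a later wave $\psi_i$ gains a factor $TK_i^2$. By H\"older's inequality for $\ps$ and \eqref{sep} for $\pl$,
\[
\Big|\int F(\psi(t))-\int F(\psi(t_{\rm in}))\Big|\ls\int\big(|\psi(t)|^p+|\psi(t_{\rm in})|^p\big)|a|\la\delta\e.
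\]

\smallskip
\noindent{\bf Step 2. Different stages.} In the units of stage $j$ we have $\|w_{\rm in}\|_1\la\delta^{-2}$ and $\|e^{is\Delta}S_j\|_\infty\la\delta\e$ for all $s$. So the contribution of $S_j$ to the last term of \eqref{exact} is admissible.

Consider $\langle Q\tilde\psi_i(t),D_j\rangle$ with $i\neq j$, and $\langle QS_i,S_j\rangle$ with $i>j$. If $\delta_j^\gamma\leq\omega\leq\delta_j^{-\gamma}$, Lemma \ref{pair} applies. Note that $G_i^2$ occurs in $\tilde\psi_i(t)$ only through times later than $t$. For more distant stages, the Cauchy--Schwarz inequality bounds $\langle QS_i,S_j\rangle$ by $\delta_i^{-C}\omega^{-1/3}$ in the units of stage $i$, and the sum over $j$ is negligible. It remains to treat $\langle Q\tilde\psi_i(t),D_j\rangle$ for distant stages. We use
\[
\|f(u)\|_{2_*}+\|\nabla f(u)\|_{2n/(n+4)}\ls1.
\]

Suppose that $\omega<\delta_j^\gamma$. On $I_j$ the dispersive estimate gives
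\[
\|\psi_i\|_{2^*}+\|\nabla\psi_i\|_{2n/(n-4)}\ls\delta^{-C}\omega^{1/2}.
\]
Indeed, the second norm decays like $\omega^2$ in the units of stage $i$, and changing units costs $\omega^{-1-C\eta}$. The sum over such $i$ is negligible.

Suppose that $\omega>\delta_j^{-\gamma}$. For $Q=-\Delta$, Bernstein's inequality gives the bound $TK_i^2$, whose sum is negligible.

For $Q=1$ or $Q=\A$, we first replace $\tilde\psi_i(t)$ by $\tilde\psi_i(2^j)$. The difference is $S_i$, which vanishes unless $2^i\leq t$. Its pairing with $D_j$ is $O(2^j)$ in the original units. The sum over all such pairs is $O(\delta(t)^\gamma t)$, which is admissible for the last stage.

We must now bound $\int_{J_j}\langle Q\phi,if(u)\rangle\,ds$, where $\phi=\sum_{\omega>\delta^{-\gamma}}\psi_i$. By gauge and rotation invariance, $\langle Q\phi,if(\phi)\rangle=0$. The integrand is therefore at most a constant times
\[
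\int|Q\phi|\big(|\phi|^{p-1}|u-\phi|+|u-\phi|^p\big)\,dx.
\]
Write $\phi=\phi_1+\pl$ and $u-\phi=u_1+u_2$, where $u_2$ is the sum of the $\psi_i$ with $\delta^{-\gamma/2}<\omega\leq\delta^{-\gamma}$. The spectrum of $\phi$ lies in $|\xi|\leq\delta^{\gamma/2-C}$, while $\|u_1\|_2\ls\delta^{-\gamma/4-C}$ and $\|u_2\|_2\ls\delta^{-\gamma}$. By \eqref{sep}, the products of $\phi$ with $u_1$ and of $\pl$ with $u_2$ are negligible. By Lemma \ref{decay} and \eqref{num2}, $\|\phi_1\|_{2^*}+\|u_2\|_{2^*}\la(\ell/T)^{1/2}$ on $I_j$. The remaining products contribute
\[
\tO\big(T(\ell/T)^{(p+1)/2}\big)=\tO(\delta^2\ell).
\]

\smallskip
\noindent{\bf Step 3. Cancellation of the spontaneous emission.} We are left with the terms
\[
-\langle Q\tilde\psi_j(t),D_j\rangle+\tfrac12\langle QS_j,S_j\rangle.
\]
By Lemma \ref{pair} we may replace $\tilde\psi_j(t)$ by $\D(\one_{J_j}H_j)$. Put $d_l=\D(\one_{J_j}G_j^l)$ for $l=1,2$.

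On $I_j$, the wave $\phi=e^{is\Delta}Q\mathsf Pd_1$ satisfies $\|x\phi\|_2+\|\phi\|_\infty\ls\delta^{-C}$. It is therefore negligible in $L^{2^*}(|x|>\delta^{-\gamma})$. Hence $\langle Q\mathsf Pd_1,D_j\rangle=\langle Qd_1,d_1+d_2\rangle$ up to a negligible error. The part $\frac12\mathsf PG_j^1$ of $H_j$, together with the term in $S_j$, thus contributes
\[
-\tfrac12\langle Qd_1,d_1+d_2\rangle+\tfrac12\langle Q(d_1+\tfrac12d_2),d_1+\tfrac12d_2\rangle=\tfrac18\langle Qd_2,d_2\rangle.
\]
This is admissible, since $\|d_2\|_2^2\ls\delta^2\ell$.

\smallskip
\noindent{\bf Step 4. The resonant terms.} Only the part $h_2\Phi_2+h_4\Phi_4$ of $H_j$ remains. By Lemma \ref{pair} we may pair it with $\D(\one_If(u))$ instead of $D_j$. Its contribution is then
\[
-\sum_{m=2,4}\mathrm{Re}\int_{J_j}\overline{h_m}\,s_m^Q\,d\tau,
\]
where $s_m^Q=s_m$, $ms_m$, $is_m'$ for $Q=1$, $\A$, $-\Delta$, respectively. By \eqref{hm}, the rates of change of mass and angular momentum are
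\[
\mathfrak m=\sum_md_m\G[-is_m],\qquad\mathfrak l=\sum_md_m\G[-ims_m].
\]
By the chain rule, the rate of change of the energy is
\[
\sum_md_m\G[s_m']=\frac d{d\tau}\G-\theta'\mathfrak m+\varphi'\mathfrak l+O(T^{-2}).
\]

Outside the exceptional set of Lemma \ref{signal}, we have exactly $\mathfrak m=M_0'$ and $\mathfrak l=L_0'$. At all times $|\mathfrak m|+|\G|\ls1/T$. The invariance of $\Upsilon_1$ gives the better bound $|\mathfrak l|\ls\ell/T$. Also $|\theta'|+\ell|\varphi'|\ls\e$. The exceptional set therefore contributes $\tO(\delta^2)$ to the mass, $\tO(\delta^2\ell)$ to the angular momentum and $\tO(\delta^2\e)$ to the energy.

We sum over the stages and use Lemma \ref{expand} for the values at $t_{\rm in}$. This completes the proof.
\end{proof}

\section{Blow-up results}\label{s6}

We can now state and prove the main result.

\begin{teore}\label{main}
Let $n\geq6$. There is $\eta_0>0$ with the following property. Let $0<\eta<\eta_0$ and $\alpha>0$, and put
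\[
\nu=\frac12+\frac{n^2+4n-28}8\,\eta.
\]
Then there exist $T^*\in(0,\infty)$, a function $u^*\in H^1(\R^n)$ with $\|u^*\|_{H^1}\leq\alpha$, and a solution $u\in C([0,T^*);H^1)$ of \eqref{nls} such that the following hold.
\begin{itemize}
\item[(i)] For all $t\in[0,T^*)$, $\big|\|\nabla u(t)\|_2^2-2\|\nabla W\|_2^2\big|\leq\alpha$.
\item[(ii)] There are continuous functions $\theta(t)\in\R$ and $z(t)\in\R^2\times\{0\}$ such that, with $\lambda(t)=(T^*-t)^\nu$,
\[
\lim_{t\to T^*}\Big\|u(t)-u^*-e^{i\theta(t)}\sum_\pm W_{\lambda(t)}(\cdot\mp z(t))\Big\|_{H^1}=0.
\]
\item[(iii)] As $t\to T^*$, we have $|z(t)|=(1+o(1))(T^*-t)^{\nu-\eta}$, and a continuous argument of $z(t)$ satisfies $|\arg z(t)|\approx(T^*-t)^{-(n^2+2n-28)\eta/4}$.
\end{itemize}
In particular, $u$ is a type II blow-up solution, and it is bounded in $H^1$.
\end{teore}

\subsection{Uniform estimates}

\begin{prop}\label{uniform}
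If $t_0$ is small, then for every dyadic $t_{\rm in}<t_0$ there are a radiation field and $\mathbf c\in[-1,1]^2$ for which $\B<1$ on $[t_{\rm in},t_0]$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1. The fixed point.} Consider the closed bounded convex set
\[
\mathcal C=[-1,1]^2\times\prod_j\big(C_0\X_j\times\X_j\times\Y_j\big),
\]
where the product is over the finitely many stages in $[t_{\rm in},t_0]$. To each point of $\mathcal C$, Section \ref{stop} associates a solution and a time $t_*$. We map the sources to the new sources of Section \ref{choice}. We map $\mathbf c$ to the point of $[-1,1]^2$ nearest to $\mathbf c-\mathbf b(t_*)$. As shown after \eqref{new}, this maps $\mathcal C$ into itself.

The sources have bounded spectrum and bounded weighted $L^1$ norms. Hence the radiation fields form a precompact subset of $C([t_{\rm in},t_0];H^1)$, and they depend continuously on the sources.

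The image point depends continuously on $(\mathbf c,\psi)$. This follows from the local theory, from \eqref{tstar}, and from the continuity of the nearest point map in a uniformly convex space. The norm $\||\A|^{1/2}g\|_2$ is continuous by interpolation with the bound on $\A g$. Thus our map is continuous and compact, and Schauder's theorem gives a fixed point. Its radiation field is self-consistent.

\smallskip
\noindent{\bf Step 2. The hyperbolic directions.} By \eqref{ode}, $\rho_\pm'=\Omega\big(\pm\sqrt{n-4}\,\rho_\pm+O(\delta^\ep)\big)$. Together with Lemma \ref{mod}, this shows that each component of $\mathbf b$ satisfies
\[
b_l'=\omega_l(t)\big(b_l+o(1)\big),\qquad\omega_l(t)>0.
\]
So once $|b_l|\geq\frac14$, the function $b_l$ keeps its sign and $|b_l|$ increases up to $t_*$.

Suppose that $b_l(t_*)>0$. At a fixed point this forces $c_l=-1$. Then $b_l(t_{\rm in})<-\frac14$, and so $b_l(t_*)<0$, a contradiction. The case $b_l(t_*)<0$ is symmetric. Hence $\mathbf b(t_*)=0$, and $|b_l|<\frac14$ on $[t_{\rm in},t_*]$.

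The normalized stable coordinates satisfy the same equation with $-\omega_l$ in place of $\omega_l$. They start at $o(1)$, so they also stay below $\frac14$ in absolute value.

\smallskip
\noindent{\bf Step 3. The remainder.} We use the original units. Let
\[
\mu=M(g)/M_0\geq0,\qquad\mathcal J=E(w)-2E(W)-E_0,\qquad\epsilon_*=\delta^{3\ep/2}\e.
\]
Lemma \ref{expand}, Lemma \ref{ang} and Proposition \ref{balance} give
\begin{equation}\label{lj}
\lambda^2=\lambda_0^2\big(1-\mu+O(\delta^{2\ep})\big),\qquad\jj=\ell_0\big(1+\mu+O(\delta^{2\ep})\big).
\end{equation}
By \eqref{o1}, $\lambda^2|v|^2=\lambda^2\jj^2/r^2+O(\epsilon_*)$. Insert these relations in the expansion of the energy. The terms linear in $\rho_1$ cancel by the choice of $\ell_0$, and we obtain
\[
\mathcal J=(n-2)m_0\kappa\e\mu+\tfrac12\HH(g)+O(\epsilon_*).
\]
Apply \eqref{coer} to $g$ and to $\vartheta h$, using \eqref{orth} and \eqref{rad2}. We get
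\begin{equation}\label{control}
c\Big(\e\mu+\frac{\|\nabla g\|_2^2}{|\log\delta|^2}+\nn_2(h)\Big)\leq\mathcal J+C\epsilon_*,\qquad c\,\nn_1(h)\leq\HH(\vartheta h)+C\epsilon_*.
\end{equation}

We have $\mathcal J(t_{\rm in})=O(\epsilon_*(t_{\rm in}))$, $L_0=M_0\ell_0$ and $E_0'=\Omega M_0\ell_0'$. So Proposition \ref{balance} gives
\[
\mathcal J(t)=O(\epsilon_*)+\int_{t_{\rm in}}^t\Big(M_0'(\jj\varphi'-\theta')-M_0'(\jj-\ell_0)\varphi'+M_0\ell_0'(\varphi'-\Omega)\Big)ds.
\]
We estimate the three terms of the integrand.

By \eqref{o1}, $\lambda^2\jj\varphi'=2\lambda^2|v|^2+O(\epsilon_*)$. By \eqref{o3} and \eqref{control}, the first term is at most
\[
-\frac{2\nu\lambda_0^2}{s\lambda^2}\,\Xi'+\frac1s\Big(-c\,\nn_1(h)+\frac{C\nn_2(h)}{|\log\delta|}+C\epsilon_*\Big).
\]
By \eqref{lj}, the second term is at most $s^{-1}(-c\e\mu+C\epsilon_*)$. Since $M_0\ell_0'\Omega\approx\eta\e/s$, \eqref{ode} and \eqref{lj} show that the third term is at most
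\[
-\frac{2M_0\ell_0'}{n-4}\,\rho_2'+\frac{C\eta}s\big(\e\mu+\nn_1(h)+\epsilon_*\big).
\]
The constants $c$ and $C$ do not depend on $\eta$. For small $\eta$, the terms in $\e\mu$ and $\nn_1(h)$ therefore have a non-positive sum.

We integrate the terms in $\Xi'$ and $\rho_2'$ by parts. In the original units $|\Xi|\la\delta\lambda_0^2$, $|\lambda'/\lambda|\ls\e/\lambda_0^2$ and $\lambda_0^2/s\leq\delta^4\e$. Both terms thus contribute $O(\epsilon_*)$. Using \eqref{control} for $\nn_2(h)$, we arrive at
\[
\mathcal J(t)\leq C_\eta\,\epsilon_*(t)+\frac C{|\log\delta(t_0)|}\int_{t_{\rm in}}^t\mathcal J_+(s)\,\frac{ds}s.
\]
Now $\epsilon_*$ is a power of $t$ with exponent larger than $\eta$. We take $t_0$ so small that $C/(\eta|\log\delta(t_0)|)\leq\frac12$. It follows that $\mathcal J\leq2C_\eta\epsilon_*$.

By \eqref{control},
\[
\mu\leq C_\eta'\delta^{3\ep/2},\qquad\|\nabla g\|_2^2\leq C_\eta'|\log\delta|^2\delta^{3\ep/2}\e.
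\]
With \eqref{lj} and Lemma \ref{ang}, this shows that the first five entries of \eqref{boot} are $o(1)$. By Step 2, $\overline\B(t_*)<1$. Hence $t_*=t_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $u_k=V_k+g_k+\psi^k$ be the solution given by Proposition \ref{uniform} for $t_{\rm in}=2^k$, and let $k\to-\infty$.

On compact subintervals of $(0,t_0]$, the sequence $(u_k)$ is bounded in $L^\infty H^1\cap L^2W^{1,2^*}$, and $(\partial_tu_k)$ is bounded in $L^\infty H^{-1}$. By Lemmas \ref{mod} and \ref{orbit}, the parameters are equicontinuous there. We normalize the angles $\theta$ and $\varphi$ modulo $2\pi$ at $t_0$.

Along a subsequence, the parameters converge locally uniformly, and $u_k(t)\to u(t)$ weakly in $H^1$ and strongly in $L^2_{\rm loc}$, for every $t\in(0,t_0]$. We may also assume that $u_k^*=e^{-it_{\rm in}\Delta}\psi^k(t_{\rm in})$ converges weakly in $H^1$ to some $u^*$.

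The limit $u$ solves the equation and lies locally in time in $L^\infty H^1\cap L^2W^{1,2^*}$. Hence $f(u)\in L^2_{\rm loc}W^{1,2_*}$, and the Strichartz estimates give $u\in C((0,t_0];H^1)$.

By \eqref{psi} and Lemma \ref{decay}, $\|\psi^k(t)-e^{it\Delta}u_k^*\|_{H^1}\ls\delta(t)^{1/4}$. By \eqref{boot}, $\|g_k(t)\|_{H^1}\ls\delta(t)$. Passing to the weak limit,
\[
\|u(t)-V(t)-e^{it\Delta}u^*\|_{H^1}\ls\delta(t)^{1/4},\qquad0<t\leq t_0.
\]
As $t\to0$ we have $\lambda/\lambda_0\to1$, $\lambda|v|\to0$, $|\tilde z-z|/\lambda\to0$ and $R_2/r_0\to\infty$. Consequently
\[
V(t)-e^{i\theta(t)}\sum_\pm W_{\lambda_0(t)}(\cdot\mp\tilde z(t))\longrightarrow0\quad\text{in }H^1.
\]
Moreover $r/r_0\to1$ and
\[
\varphi'=(1+o(1))\Omega\approx t^{-1-(d_n-n/2)\eta},\qquad d_n-\tfrac n2=\tfrac14(n^2+2n-28)>0.
\]
If $t_0$ is small, Lemma \ref{rad} gives $\|u^*\|_{H^1}\leq\alpha$, and (i) holds on $(0,t_0]$.

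Set $T^*=t_0$. The function $\overline{u(T^*-t)}$ solves \eqref{nls} and satisfies (i)--(iii), with $\overline{u^*}$, $-\theta$ and $\tilde z$ in the roles of $u^*$, $\theta$ and $z$. By (ii), its gradient concentrates at the origin as $t\to T^*$. It therefore has no limit in $\dot H^1$, and $T^*$ is its maximal time of existence. \qed

\begin{obs}
For $n=6$, equation \eqref{nls} satisfies hypotheses (H1)--(H8) of \cite{NP}, with $l=1$ and $F(z)=|z|^3/3$. Thus the blow-up alternative in terms of the $H^1$ norm, which holds for that class of systems when $n\leq5$, is false for it when $n=6$.
\end{obs}

\begin{obs}
We make no claim about the stability of these solutions, or about their regularity beyond $H^1$. The rotation is essential to the construction, so the theorem says nothing about radial solutions.
\end{obs}

\end{document}
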